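# Semisimplicity and convergence of big quantum cohomology for cellular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the big quantum cohomology of every smooth projective variety paved by affine spaces is generically semisimple and convergent. This includes every smooth projective variety with a torus action having finitely many fixed points. The proof has two independent parts. First, the failure of semisimplicity is measured by an integer that is additive on the Grothendieck group of varieties. Second, formal generic semisimplicity always implies convergence.

## 1. Introduction

All varieties are complex. Call a smooth projective variety *semisimple* if its big quantum cohomology, viewed as a formal family of algebras, is generically semisimple.

Dubrovin's conjecture [D2], extended beyond Fano varieties by Bayer [Ba], predicts that these are exactly the varieties with a full exceptional collection. Cellular varieties are expected to have both properties. A separate expectation, going back to Kontsevich and Manin, is that the series defining the quantum product converge.

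### Previous results

**Semisimplicity** is known for toric varieties [I1]. It is preserved by blowing up points [Ba], and there are decomposition theorems for general blowups [I2] and projective bundles [IK]. After partial results, including [PS, IK], Li, Liu, Yu and Zhang [LLYZ] recently proved it for all flag varieties G/P, using mirror symmetry.

Other varieties with torus actions have been treated individually. Examples are the Cayley Grassmannian [BM] and the hyperplane section of IG(2,6) [BBP]; see also [HM]. For hyperplane sections of adjoint and coadjoint varieties in general, [BBP] gives only a reduction.

**Convergence** is known in the following cases, among others:

- toric varieties, and Fano manifolds with cohomology generated by divisors [I1];
- Fano manifolds with semisimple *small* quantum cohomology [Co];
- flag varieties [LLYZ];
- GKM manifolds, which have finitely many fixed points and finitely many one-dimensional orbits [I3, Mi].

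Coates and Iritani [CI] prove convergence in higher genus, assuming both semisimplicity and genus-zero convergence.

### New results

Let ν(X) be the number of geometric points in the generic fibre of the spectrum of the even big quantum cohomology. Define the *defect*

$$\delta(X)=\dim H^*(X,\mathbb C)-\nu(X)\ \ge 0 .$$

Thus X is semisimple exactly when δ(X)=0. Let 𝕃 be the class of the affine line in the Grothendieck ring K₀(Var).

**Theorem A.** *The defect extends to an additive map δ: K₀(Var) → ℤ with δ(1)=0 and δ(𝕃a)=δ(a). For smooth projective X, the following hold.*

1. *If p(𝕃)[X] ∈ ℤ[𝕃] for an integer polynomial p with p(1)≠0, then X is semisimple. In particular this holds if X is paved by affine spaces.*
2. *If a torus acts on X, then δ(X) is the sum of the defects of the fixed components. So X is semisimple if and only if every fixed component is.*
3. *K-equivalent smooth projective varieties have the same defect.*

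**Theorem B.** *If X is semisimple, its big quantum product converges near the large radius limit. Moreover, finitely many Gromov–Witten invariants determine the product, in the sense made precise in §5.*

There is no Fano hypothesis, group action, or condition on small quantum cohomology in Theorem B. It removes the genus-zero convergence and analytic semisimplicity hypotheses from [CI, Theorem 1.4]. Hence the all-genus ancestor potential of every semisimple variety converges in the sense of that paper.

**Corollary C.** *The following smooth projective varieties have generically semisimple and convergent big quantum cohomology:*

1. *those with a torus action having finitely many fixed points, including all GKM manifolds;*
2. *those on which a reductive group acts with finitely many orbits, including all spherical ones;*
3. *all smooth hyperplane sections of adjoint and coadjoint varieties;*
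4. *Hilbert schemes of points on rational surfaces;*
5. *moduli of stable representations of an acyclic quiver, for a dimension vector that is coprime for the stability condition.*

The varieties in (4) have full exceptional collections [KS], so the Dubrovin–Bayer conjecture holds for them. We construct no exceptional collections and do not prove that conjecture in general.

### Related ideas

Benedetti and Manivel [BM] study the Cayley Grassmannian CG, a variety with three G₂-orbits. Their main idea is that associativity determines the whole small quantum product from a few low-degree invariants. Theorem B includes a similar determinacy statement for the big product: beyond a finite order, associativity becomes a recursion that can be both solved and majorized.

They also exhibit an isomorphism between a blowup of CG and a blowup of G(4,6), as a way to transfer information between the two varieties. Blowup relations also appear in the proof of Theorem A.

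Additivity of spectral data under blowups underlies the theory of atoms [KKPY], and its connection with Bittner's presentation of K₀(Var) is noted in [CKK]. What is new in Theorem A is its use, together with the nonnegativity of δ, to prove semisimplicity. Deducing convergence from a regular singular linearization is an idea of Malgrange [Ma]. The main new analytic step is Lemma 5.2, which establishes that regularity.

## 2. Conventions

Let X be connected; ν and δ are extended additively to disjoint unions. Put H=H^{ev}(X,ℂ), with its Poincaré pairing and unit e. Curve classes are taken modulo torsion.

Choose a homogeneous rational basis φ₁,…,φₙ of H. We require that φ₁,…,φ_ρ be integral ample classes forming a basis of NS(X)_ℚ, and that any other basis vectors of degree two vanish on curves. Write t=Σtᵢφᵢ.

By the divisor, fundamental class and dimension axioms, each structure constant of the quantum product ⋆ has the form

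$$\sum_{d\ \mathrm{effective}}P_d(t)\,Q^d e^{d\cdot t}, \tag{2.1}$$

where P_d is a *polynomial* in the coordinates of H^{≥4}. Set

$$Q^de^{d\cdot t}=\prod_{i\le\rho}x_i^{\phi_i\cdot d},\qquad x_i=t_i\quad(i>\rho).$$

The structure constants then lie in ℚ[[x]]. *Convergence* means convergence near x=0. The derivation ∂ᵢ=∂/∂tᵢ acts as xᵢ∂/∂xᵢ for i≤ρ, and as ∂/∂xᵢ otherwise.

In characteristic zero, the number of geometric points of a finite commutative algebra equals the rank of its trace form. So ν(X) is the rank of the matrix with entries tr(φᵢ⋆φⱼ⋆).

Let Cᵢ be the operator φᵢ⋆. Let U be quantum multiplication by the Euler field c₁(X)+Σ(1−½deg φᵢ)tᵢφᵢ. Define μ(φᵢ)=½(deg φᵢ−dim X)φᵢ. The operators U and Cᵢ are self-adjoint, and μ is skew-adjoint. Associativity and homogeneity give the standard identities

$$[U,C_i]=[C_i,C_j]=0,\qquad \partial_iU=C_i+[C_i,\mu],\qquad C_ie=\phi_i. \tag{2.2}$$

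## 3. Additivity of the defect

Let M be connected, smooth and projective. Consider either of these situations.

- **(a)** Y is the blowup of M along a connected smooth Z of codimension r≥2. The list (X_j) consists of M and r−1 copies of Z.
- **(b)** Y=ℙ(V) for a vector bundle V of rank r≥2 on M, twisted so that V^∨ is globally generated. The list (X_j) consists of r copies of M.

We use the following result, with the odd variables set to zero.

**Decomposition theorem** ([I2, Theorem 1.1 and Corollary 1.2]; [IK, §§1.2 and 5]). *Let k=ℂ((q^{−1/m})) for a suitable m. Let R=k[[Q_M,t]], where Q_M is the Novikov variable of M and t denotes coordinates on H^{ev}(Y). There is a formal change of variables t↦(σ_j(t)), with σ_j∈H^{ev}(X_j)⊗R and with invertible Jacobian at Q_M=t=0, whose differential is an algebra isomorphism*

$$\big(H^{ev}(Y)\otimes R,\star_t\big)\cong\prod_j\big(H^{ev}(X_j)\otimes R,\star_{\sigma_j(t)}\big).$$

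Here the Novikov variables of Y and X_j are replaced according to a rule

$$Q^d\mapsto Q_M^{f_*d}q^{\ell(d)},$$

where f is the natural map to M and ℓ is linear. For Y this rule is injective on monomials. Each σ_j is homogeneous of degree two and deg q>0, so its H²-component at Q_M=t=0 is a complex class. Thus substitution of σ_j in (2.1) is well defined.

The rule need not be injective for Z. We therefore check that the parameters σ_j are sufficiently generic.

**Lemma 3.1.** *A nonzero series of the form (2.1) for X_j has nonzero image in R.*

*Proof.* Let ω be an integral ample class on M. Its restriction to X_j is ample. Let b be the least value of ω·f_*d for which P_d≠0. The part of the image of ω-degree b is the finite sum

$$\sum_{\omega\cdot f_*d=b}Q_M^{f_*d}q^{\ell(d)}e^{d\cdot\sigma^\circ}P_d(\sigma^\circ),\qquad \sigma^\circ=\sigma_j|_{Q_M=0}.$$

Write σ°=σ°(0)+y. By invertibility of the Jacobian, the components of y are part of a formal coordinate system of k[[t]]. For distinct d, the exponentials e^{d·y} are linearly independent over k[y]. Translation does not annihilate a nonzero polynomial, so the sum is nonzero. ∎

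Apply the lemma to the minors of the trace form of X_j. Its rank is unchanged on passing to the domain R. The same is true for Y, by injectivity on monomials. The trace form of a product of algebras is an orthogonal sum, so ν(Y)=Σν(X_j).

Total Betti numbers satisfy the same formula. Hence

$$\delta(\mathrm{Bl}_ZM)=\delta(M)+(r-1)\delta(Z),\qquad \delta(\mathbb P(V))=r\,\delta(M). \tag{3.1}$$

Bittner [Bi, Theorem 3.1 and Remark 3.2] presents the group K₀(Var) by generators the smooth projective varieties, with relations [∅]=0 and

$$[\mathrm{Bl}_ZM]-[E]=[M]-[Z],$$

where E is the exceptional divisor. We may blow up one component of Z at a time. Then δ(E)=rδ(Z), so (3.1) shows that δ respects the relation. Centres of codimension zero or one impose no further condition.

Thus δ extends to K₀(Var). The identity δ(M×ℙ¹)=2δ(M) gives δ(𝕃a)=δ(a) on generators, hence for all a. Clearly δ(point)=0. This proves the first assertion of Theorem A.

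## 4. Consequences of additivity

### Proof of Theorem A(1) and A(2)

The map δ vanishes on ℤ[𝕃], and δ(p(𝕃)[X])=p(1)δ(X). This proves (1).

For (2), choose a one-parameter subgroup with the same fixed locus as the torus. The Białynicki-Birula decomposition [BB] gives [X]=Σ_F 𝕃^{n_F}[F], summed over the fixed components. Hence δ(X)=Σδ(F). Every summand is nonnegative, which gives the equivalence.

### Proof of Theorem A(3)

We adapt the familiar weak factorization argument for stringy Euler numbers. Let D=ΣDᵢ be a simple normal crossing divisor on a smooth projective W, with positive weights bᵢ. Let D_J° be the set of points lying on exactly the components indexed by J. Put

$$I(W)=\sum_J\frac{\delta(D_J^\circ)}{\prod_{i\in J}b_i}.$$

Blow up a connected smooth centre of codimension c having normal crossings with D. Suppose it is contained in exactly D₁,…,D_l. Give the exceptional divisor the weight b₀=b₁+⋯+b_l+c−l.

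Over each stratum of the centre, the new strata are Zariski locally trivial fibrations. Their fibres are the strata of ℙ^{c−1} cut out by l coordinate hyperplanes. Each fibre has class in ℤ[𝕃], and its value at 𝕃=1 is the number of coordinate points it contains. The weighted contribution of the whole fibre is therefore

$$\frac{b_1+\dots+b_l+c-l}{b_0b_1\cdots b_l}=\frac1{b_1\cdots b_l}.$$

So the blowup does not change I.

Now let W→X be a birational morphism that is an isomorphism over a dense open set, whose complement in W is D. Take bᵢ=1+ord_{Dᵢ}K_{W/X}. These weights obey the rule above.

If W is obtained by principalizing the complement of that open set, it follows that I(W)=δ(X). Weak factorization with normal crossing boundary [AKMW, Theorem 0.3.1] connects any other W to this one by such blowups and their inverses, all over X. So I(W)=δ(X) in general.

Two K-equivalent varieties have a common model W with the same boundary and the same weights. Their defects are therefore equal. ∎

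### Proof of Corollary C

Given Theorem B, it suffices to prove semisimplicity.

**(1)** This is Theorem A(2).

**(2)** Let T be a maximal torus of the group G. At a T-fixed point, the tangent space to the G-orbit is a quotient of 𝔤/𝔱, so it has no zero weight. Each orbit therefore has finitely many fixed points, and (1) applies.

**(3)** A general hyperplane section is stable under a maximal torus [BP, Theorem 1.2], so (1) applies to it. All smooth sections are deformation equivalent, and δ is deformation invariant because Gromov–Witten invariants are.

**(4)** A rational surface S has class 1+b𝕃+𝕃² with b≥1. By [Gö], the class of each Hilbert scheme is an integer polynomial in 𝕃 and the classes [Sym^m S]. Also [Sym^m 𝔸^j]=𝕃^{mj}, and the classes of symmetric powers depend only on [S]. So the Hilbert scheme has class in ℤ[𝕃].

**(5)** Let R_d be the representation space, G=∏GL(dᵢ), and T its diagonal torus. Work in the Grothendieck group of T-varieties, with only the scissor relations. We claim that, for every d, the class of the semistable locus R_d^{ss} is an integer combination of linear representations of T.

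By [Re, §3], each unstable Harder–Narasimhan stratum is G×^P Z for a parabolic subgroup P. As a T-variety, Z is the product of a linear representation and semistable loci for smaller dimension vectors. Over a Bruhat cell of G/P, the stratum is the product of a linear representation and a Weyl translate of Z. The claim follows by induction on Σdᵢ.

Every T-variety has a finite partition into pieces (T/T′)×B, with trivial action on B. Summing the classes [B] defines a homomorphism o to K₀(Var); independence of the partition follows by common refinement. For a linear representation, the partition by vanishing of weight coordinates gives tori B. Hence o(R_d^{ss})∈ℤ[𝕃].

For coprime d, the moduli space 𝓜 carries universal bundles. So R_d^{ss}→𝓜 is a Zariski locally trivial G/ℂ*-bundle, and o(R_d^{ss})=[G/T][𝓜]. The class [G/T] is a polynomial in 𝕃 with value ∏dᵢ! at 𝕃=1. Theorem A(1) applies. ∎

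## 5. Semisimplicity implies convergence

Write θ=s d/ds, and let Sym be the space of self-adjoint operators on H. For a polynomial v∈H[s], consider the system

$$\theta U=C+[C,\mu],\qquad [U,C]=0,\qquad Ce=v. \tag{5.1}$$

**Proposition 5.1.** *Let Û,Ĉ∈Sym[[s]] solve (5.1). Assume that, over ℂ((s)), the operator Û has nonzero discriminant and has e as a cyclic vector. Then Û converges. Any formal solution agreeing with it to sufficiently high order equals it.*

### Proof of Theorem B from Proposition 5.1

Over an algebraic closure of Frac ℂ[[x]], the normalized idempotents form an orthonormal common eigenbasis for U and the Cᵢ. Let u₁,…,uₙ be the eigenvalues of U. Taking diagonal entries in (2.2) shows that ∂ᵢu_j is the corresponding eigenvalue of Cᵢ. Distinct idempotents give distinct characters, so the u_j are distinct. Thus disc U≠0.

Choose a∈ℂⁿ outside the zero set of the lowest homogeneous part of disc U, and restrict to the line x=sa. Then (2.2) gives (5.1), with

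$$v=\sum_{i\le\rho}\phi_i+s\sum_{i>\rho}a_i\phi_i,\qquad C=v\star .$$

An element with n distinct eigenvalues generates the algebra, so e is cyclic. By the proposition, U(sa) converges. An operator commuting with U is determined rationally by U and its value on e. Hence each Cᵢ(sa) converges too.

Let f=Σf_m be an entry of Cᵢ, decomposed into homogeneous polynomials. The closed sets

$$\{a:\ |f_m(a)|\le N^m\text{ for all }m\ge1\},\qquad N=1,2,\dots,$$

cover a nonempty open set. By Baire's theorem, one of them contains a polydisc. Cauchy's estimates on that polydisc bound the polynomial f_m by K^m on the unit polydisc, for some K and all m≥1. So f converges near zero.

The precise determinacy statement is this: *there is N such that (U,Cᵢ) is the only self-adjoint solution of (2.2) over ℚ[[x]] with its N-jet.* To prove it, choose a with coordinates algebraically independent over ℚ. By the proposition, two solutions with the same sufficiently long jet agree on x=sa. Restriction to this line is injective on ℚ[[x]]. ∎

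### Proof of Proposition 5.1

Put Δ(U)=det(e,Ue,…,U^{n−1}e). Where Δ≠0, write v=Σc_jU^je. The last two equations of (5.1) say exactly that C=C(s,U):=Σc_jU^j. So (5.1) is a differential equation on Sym,

$$\theta U=\mathcal F(s,U),\qquad\text{with }\Delta\cdot\mathcal F\text{ polynomial}. \tag{5.2}$$

If A is a variation of U and B=∂_UC(A), the linearized equations are

$$\theta A=B+[B,\mu],\qquad [U,B]+[A,C]=0,\qquad Be=0. \tag{5.3}$$

The following lemma is proved in §6.

**Lemma 5.2.** *Let (U,C) be a self-adjoint holomorphic solution of (5.1) in a sector around the positive real axis, asymptotic to (Û,Ĉ) at zero. If a solution of (5.3) satisfies A,B=O(e^{−c/s}) as s↓0, with c>0, then A=0.*

**Step 1. The linearization along Û is regular singular.**

Suppose not. By the Hukuhara–Turrittin theorem, after replacing s by a root, it has a formal solution

$$e^{\varphi(s)}s^\alpha\hat\eta(s),\qquad 0\ne\varphi\in s^{-1}\mathbb C[s^{-1}],\quad 0\ne\hat\eta\in\mathrm{Sym}[[s]].$$

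This change of variable preserves the form of (5.1), after rescaling C and v. The pair $(\hat U,\hat\eta)$ is a formal power series solution of

$$\theta U=\mathcal F(s,U),\qquad \theta\eta=\partial_U\mathcal F(s,U)\eta-(\theta\varphi+\alpha)\eta .$$

Subtract a long truncation from the unknowns and divide by the corresponding power of s. Since Δ(Û)≠0, the denominator becomes a power of s times a unit. The system takes the form s^N y′=f(s,y), with f holomorphic near the origin.

By Braaksma's theorem [Br], a formal power series solution of such a system is multisummable. In particular, for all but finitely many directions, it is the asymptotic expansion of a holomorphic solution in a sector around that direction.

Choose such a direction in which the leading term of φ has negative real part, and rotate it to the positive axis. Then A=e^φ s^α η is a nonzero solution of the linearized equation. Both A and B are O(e^{−c/s}), since 1/Δ(U) grows at most polynomially. This contradicts Lemma 5.2.

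**Step 2. A convergent recursion.**

By Step 1, there is an invertible matrix P over ℂ((s)) such that

$$\mathcal L=P^{-1}\partial_U\mathcal F(s,\hat U)P-P^{-1}\theta P$$

has no pole. Truncating P at high order, we may assume that it is a Laurent polynomial.

Let U_N be the truncation of Û at order 2N, and substitute U=U_N+s^NPy. For a fixed sufficiently large j, the function

$$s^j\mathcal F(s,\hat U_{\le j}+s^jz)$$

is holomorphic near (s,z)=(0,0). Taylor's formula therefore turns (5.2) into

$$\theta y=(\mathcal L-N)y+O(s^{N-N_0}),$$

with N₀ independent of N. For large N, this has the form

$$\theta y=(\mathcal L(0)-N)y+s\,f(s,y),$$

with f holomorphic near the origin. The series Û corresponds to a formal solution with y(0)=0.

The coefficients of any such solution satisfy

$$(m+N-\mathcal L(0))\,y_m=[s^m]\,\big(s f(s,y)\big).$$

The right side involves only earlier coefficients. For large N, all the matrices on the left have inverses of norm at most one. The solution is therefore unique. It is majorized by the analytic solution of z=s f⁺(s,z), where f⁺ is a scalar majorant of f. This proves convergence and determinacy. ∎

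## 6. Proof of Lemma 5.2

Use an orthonormal basis of H. Throughout, 0<s≤s₀ with s₀ small. Call a quantity *moderate* if it is O(s^{−N}) for some N. The matrices U and C are bounded.

Equations (5.1) imply the compatibility of the linear system

$$w\partial_wY=(wU+\mu)Y,\qquad \theta Y=wCY. \tag{6.1}$$

We first bound its canonical solutions subexponentially in 1/s. We then show that (A,B) comes from a gauge transformation that is entire in w, and apply Liouville's theorem.

### Step 1. Eigenvalues

By the Newton–Puiseux and Rouché theorems, the eigenvalues of U satisfy

$$u_j-u_i=c_{ij}s^{b_{ij}}(1+o(1)),\qquad c_{ij}\ne0,\quad b_{ij}\ge0\qquad(i\ne j).$$

Multiplying U,C,A,B,v by one constant, we may assume that no c_{ij} is real. Then we can choose small ε>0 and s₀ so that each difference κ=u_j−u_i, i≠j, has two properties.

- There is a unit complex number ζ_{ij}(s) with |arg ζ_{ij}|<π/2−2ε and Re(ζ_{ij}κ)=0.
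- For 0<σ≤s≤s₀,

$$|\kappa(s)/\kappa(\sigma)|\ge\tfrac12,\qquad |\arg(\kappa(s)/\kappa(\sigma))|\le\varepsilon. \tag{6.2}$$

Let u=diag(uᵢ). Let Ψ be a complex orthogonal matrix of eigenvectors ψᵢ, depending holomorphically on s. It is moderate, because

$$\psi_i\psi_i^T=\prod_{j\ne i}\frac{U-u_j}{u_i-u_j}.$$

Taking diagonal entries in (5.1) gives Ψ⁻¹CΨ=θu. The matrix V=Ψ⁻¹μΨ is skew-symmetric, so its diagonal is zero.

### Step 2. Canonical solutions

Put Σ_±={w≠0 : |arg(±w)|≤π/2+ε}. We use the classical theory of an irregular singular point with distinct leading eigenvalues; see [JMU] or [D1, Lecture 3].

On Σ_±, the first equation of (6.1) has a unique fundamental solution

$$Y_\pm=\Phi_\pm e^{wu},\qquad \Phi_\pm\to\Psi\quad(w\to\infty).$$

It depends holomorphically on s and has an asymptotic expansion Φ_±∼Ψ(1+Φ₁/w+⋯), locally uniformly in s. Since tr μ=0, the determinant of Φ_± is independent of w, and so has modulus one.

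These solutions also satisfy the second equation of (6.1). To recall why, note that J=Y⁻¹(θY−wCY) is independent of w by compatibility. As w→∞,

$$e^{wu}Je^{-wu}\to\Psi^T\theta\Psi-[\theta u,\Phi_1],$$

which has zero diagonal. Each e^{w(uᵢ−u_j)} with i≠j is unbounded on Σ_±, so J=0.

We need an estimate at infinity that is uniform as s→0:

$$\Phi_\pm\text{ is moderate, uniformly on }\Sigma_\pm\cap\{|w|\ge s^{-N}\},\text{ for some }N. \tag{6.3}$$

Set Γ_{ij}=V_{ij}/(u_j−uᵢ) and Γ_{ii}=0. Both V and Γ are moderate. The substitution Φ=Ψ(1+Γ/w)Z gives

$$\partial_wZ=[u,Z]+\varrho Z,\qquad \varrho=w^{-2}(1+\Gamma/w)^{-1}(V+1)\Gamma .$$

Let d(w) be the distance from w to the cone {|arg(−w)|≤π/2−2ε}, and let Ω={d(w)>r}. Put ζ_{ii}=1. The function d is nondecreasing along each direction ζ_{ij}. On Ω consider

$$Z_{ij}(w)=\mathrm{Id}_{ij}-\int_0^\infty e^{-t\zeta_{ij}(u_i-u_j)}(\varrho Z)_{ij}(w+t\zeta_{ij})\,\zeta_{ij}\,dt .$$

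The exponential has modulus one, and ∫₀^∞|w+tζ_{ij}|⁻²dt≤π/d(w). Take r to be a sufficiently large power of 1/s. The integral operator then has norm at most ½ on bounded holomorphic matrices on Ω.

Its fixed point solves the differential equation, is bounded independently of s, and tends to the identity in Σ₊. By uniqueness it gives Φ₊. Since d(w)≥|w| sin ε on Σ₊, we obtain (6.3). The argument for Σ₋ is symmetric.

### Step 3. A subexponential bound

We claim that, for some constant K,

$$\|\Phi_\pm(w,s)\|+\|\Phi_\pm(w,s)^{-1}\|\le e^{K(\log s)^2}\qquad(w\in\Sigma_\pm,\ |w|\ge1). \tag{6.4}$$

On |w|=1, the matrices Φ_± are moderate. This follows from θY=wCY and Gronwall's inequality, since C and u are bounded.

On each component of Σ₊∩Σ₋ we have Y₊=Y₋S. The Stokes matrix S is independent of both w and s, by (6.1). Also

$$\Phi_-^{-1}\Phi_+=e^{wu}Se^{-wu}\to1\qquad(w\to\infty).$$

So an off-diagonal entry S_{ij} can be nonzero only if Re w(uᵢ−u_j)<0 throughout that component. The same holds for S⁻¹. Consequently

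$$\big|\log\|\Phi_+\|-\log\|\Phi_-\|\big|\le K_0$$

on the overlaps, with K₀ independent of w and s.

Choose a>0 with 2πεa>K₀. Using the principal logarithm, define

$$f_\pm=\log\|\Phi_\pm\|+a\,\mathrm{Re}\big((\log(\pm w))^2\big).$$

These functions are subharmonic in w. On an edge of Σ₊ we have f₊−f₋≤K₀−2πεa<0, and the symmetric inequality holds on the edges of Σ₋. Hence the maximum of those f_± that are defined at w is a subharmonic function on all of ℂ*.

On the circles |w|=1 and |w|=s^{−N}, this function is bounded above by a constant times (log s)². The maximum principle gives the same bound between the circles. Since Re((log(±w))²)≥−π², this bounds Φ_± there. Outside the larger circle, use (6.3). The inverses are bounded using |det Φ_±|=1. This proves (6.4).

### Step 4. An entire gauge transformation

Let Π(w;s,σ) be the transport from σ to s for θY=wCY. It is entire in w. As C is bounded, ‖Π^{±1}‖≤(s/σ)^{K|w|} for σ≤s. Define

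$$g(w,s)=\int_0^s\Pi(w;s,\sigma)\,wB(\sigma)\,\Pi(w;s,\sigma)^{-1}\,\frac{d\sigma}{\sigma}.$$

The exponential decay of B shows that g is entire in w, with g(0,s)=0. It also gives g=O(e^{−c/(2s)}), locally uniformly in w.

We claim that

$$\theta g-w[C,g]=wB,\qquad w\partial_wg-[wU+\mu,g]=wA. \tag{6.5}$$

The first equation holds by construction. For the second, put Θ=θ−w ad C and 𝒟=w∂_w−ad(wU+μ). These operators commute. By (5.3),

$$\Theta(\mathcal Dg-wA)=w\big(B+[B,\mu]-\theta A\big)-w^2\big([U,B]+[A,C]\big)=0 .$$

For fixed w, the matrix 𝒟g−wA decays faster than every power of s. The polynomial bound on Π^{±1} therefore forces it to vanish.

### Step 5. The function g has at most linear growth in w

Fix s. Let |w|≥2 and choose the sign so that ±Re w≥0. We drop the subscript ±. Put h=Y⁻¹gY, fix an entry (i,j), and write κ=u_j−uᵢ. By (6.1) and (6.5),

$$dh_{ij}=e^{w\kappa}\Big(\Phi^{-1}\big(A\,dw+wB\,\tfrac{ds}{s}\big)\Phi\Big)_{ij}. \tag{6.6}$$

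For 0<σ≤s, consider the path

$$w(\sigma)=w\,\kappa(s)/\kappa(\sigma)\quad(i\ne j),\qquad w(\sigma)=w\quad(i=j).$$

By (6.2), it stays in Σ_±∩{|w|≥1}. The exponential in (6.6) is constant along it.

First, h_{ij}(w(σ),σ)→0 as σ→0. Indeed, h is exponentially small on the unit circle, by Step 4 and (6.4). At fixed σ, join the unit circle radially to w(σ). This segment has length moderate in σ, and its points w′ satisfy |w′κ(σ)|≤|wκ(s)|. By (6.4), the integral of (6.6) along the segment is

$$O\big(\sigma^{-N}e^{2K(\log\sigma)^2-c/\sigma}\big),$$

which tends to zero.

We may therefore compute h_{ij}(w,s) by integrating (6.6) along the path (w(σ),σ). The ratio w(σ)/w does not depend on w. Both this ratio and its derivative are moderate in σ, since θκ is bounded and 1/κ is moderate. Hence

$$|h_{ij}(w,s)|\le K_s\,|w|\,|e^{w\kappa(s)}|\int_0^s\sigma^{-N}e^{2K(\log\sigma)^2-c/\sigma}\,d\sigma,$$

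with K_s independent of w. The integral is finite.

The (i,j) entry of Φ⁻¹gΦ is e^{−wκ(s)}h_{ij}. For fixed s, both Φ and Φ⁻¹ are bounded on |w|≥1. So g(w,s)=O(|w|) in both half-planes.

### Step 6. Conclusion

By Liouville's theorem and g(0,s)=0, we have g=wG(s). Comparing powers of w in (6.5) gives

$$\theta G=B,\qquad [U,G]=0,\qquad A=G+[G,\mu].$$

Thus θ(Ge)=Be=0. Since G→0 as s→0, it follows that Ge=0. The operator G commutes with U and kills the cyclic vector e, so G=0. Therefore A=0. ∎

This completes the proofs of Proposition 5.1, Theorem B and Corollary C.
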